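# Stein's method for the ground state energy of the Sherrington–Kirkpatrick model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state energy of the Sherrington–Kirkpatrick model with $N$ spins is of order $N$, and its leading term does not depend on the law of the couplings. The correction to its mean and its fluctuations are predicted to have orders $N^{1/3}$ and $N^{1/6}$, far below the error $N^{3/4}$ of the classical comparison between $\pm1$ and Gaussian couplings. In this paper, we use Stein's method for functions of a multivariate normal vector to show that the Wasserstein distance between the two ground state energies is $O(\log^2N)$. Thus finite-size corrections and limit laws are universal on every polynomial scale. The bound holds for all bounded independent couplings whose first three moments are Gaussian, uniformly over arbitrary external potentials and constraints, and in this generality it is optimal up to the logarithmic factor. At positive temperature and zero field, a symmetry argument removes the third moment condition and gives a bound of the optimal order $O(1)$. We give applications to superconcentration, to the central limit theorem in an external field, and to extremal cuts of dense random graphs.

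## 1. Introduction

### 1.1. Universality in the Sherrington–Kirkpatrick model

In 1975, Sherrington and Kirkpatrick [17] proposed the following mean-field model of a spin glass. Let $\mathcal E$ be the set of two-element subsets of $[N]$, $N\ge2$. For $\sigma\in\{-1,1\}^N$ and $e=\{i,j\}$ write $\sigma_e=\sigma_i\sigma_j$. Given couplings $x\in\mathbb R^{\mathcal E}$, put
$$
H_x(\sigma)=w(\sigma)+\frac1{\sqrt N}\sum_{e\in\mathcal E}x_e\sigma_e,\qquad 
M(x)=\max_\sigma H_x(\sigma),\qquad 
F_\beta(x)=\frac1\beta\log\sum_\sigma \mathrm e^{\beta H_x(\sigma)} .
$$
We call $M$ the ground state energy. The usual model has $w=0$, or $w(\sigma)=b\sum_i\sigma_i$ in an external field. We allow any $w:\{-1,1\}^N\to\mathbb R\cup\{-\infty\}$ that is not identically $-\infty$. Throughout, $g$ is a standard Gaussian vector in $\mathbb R^{\mathcal E}$, and $\xi$ is a vector, independent of $g$, of independent random variables with mean zero and variance one.

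For $w=0$, the ratio $M(g)/N$ converges to a constant $\mathsf P_*$ given by the Parisi formula [13, 19]. The physics literature predicts that $N\mathsf P_*-\mathbb EM$ is of order $N^{1/3}$ and that $M$ fluctuates on the scale $N^{1/6}$ [2, 16], although some simulations favour $N^{1/4}$ for the latter. Simulations have been carried out both with $\pm1$ couplings [4] and with Gaussian couplings [14]. This raises the question of whether the two models agree on these scales.

That they agree to leading order is well known [18, 5, 6]. The proofs replace $M$ by $F_\beta$, at a cost of $O(N/\beta)$, and then use a Taylor expansion. The expansion costs $O(\beta^2\sqrt N)$ in general, and $O(\beta^3)$ if the third moments vanish. Optimising over $\beta$ gives errors $N^{5/6}$ and $N^{3/4}$, respectively. At positive temperature, Chen and Lam [8] have shown that superconcentration is also universal. For the ground state energy, we know of no comparison in the literature that reaches either of the scales $N^{1/3}$ and $N^{1/6}$.

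### 1.2. The transfer principle for a non-smooth function

The law of $M(g)$ is not explicit, so we have no Stein equation for it. Gaunt [10] developed a way around this kind of difficulty. To compare $F(\xi)$ with $F(g)$, one uses the multivariate normal Stein equation [3, 12] with the composite test function $f=h\circ F$:
$$
\Delta\phi(x)-x\cdot\nabla\phi(x)=f(x)-\mathbb Ef(g).
$$
Its solution is
$$
\phi(x)=-\int_0^1\frac{f_t(\sqrt{1-t}\,x)-\mathbb Ef(g)}{2(1-t)}\,\mathrm dt,\qquad f_t(z)=\mathbb Ef(z+\sqrt t\,g).\tag{1.1}
$$
The derivatives of $\phi$ need not be bounded uniformly. It is enough to dominate them by functions whose expectations can be controlled. For smooth functions of sums of $n$ variables, [10] obtains in this way the rate $n^{-1}$ in two situations: when three moments match, and when two moments match and the function is even. We prove a counterpart of each result.

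The obstacle is that $M$ is only Lipschitz. Its second derivative in $x_e$ is carried by ties between the best configuration with $\sigma_e=1$ and the best one with $\sigma_e=-1$. We move two further derivatives onto the couplings adjacent to $e$, whose Gaussian parts together have variance of order $t$, rather than $t/N$. This creates ties among three or four configurations. We bound these by ties between two configurations, by integrating by parts in directions that favour all the tied configurations at once. The cost of doing so is controlled by the norms of the principal submatrices of $g$.

Two earlier ideas lie behind this argument. Moving in a direction that favours the maximiser is the monotonicity used in anti-concentration bounds for Gaussian maxima [9]. The use of principal submatrices is inspired by the stability argument of Palmer and Pond [15] for small local fields.

### 1.3. Summary of results

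In Section 2, we bound the fourth derivatives of the integrand in (1.1). In Section 3, we deduce our main result, Theorem 3.2: if $|\xi_e|\le B$ and $\mathbb E\xi_e^3=0$ for all $e$, then for every $w$
$$
d_{\mathrm W}\big(M(\xi),M(g)\big)\le CB^4\log^2N .
$$
Here $d_{\mathrm W}$ is the Wasserstein distance between the laws, and neither variable is centred or rescaled. This answers the question of Section 1.1 affirmatively on every scale larger than $\log^2N$. It is a comparison theorem, and does not determine the Gaussian exponents.

Corollary 3.3 treats unbounded couplings and positive temperatures. Theorem 3.4 removes the third moment condition when $w=0$ and $\beta$ is finite. Skewed couplings at zero temperature are not covered. Optimality is discussed in Proposition 3.5, and examples are given in Section 3.3.

The letter $C$ denotes an absolute constant that may change from line to line. We write $\mathcal H_k$ for the class of smooth $h:\mathbb R\to\mathbb R$ with $\|h^{(j)}\|_\infty\le1$ for $1\le j\le k$.

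## 2. Bounds for derivatives of the solution of the Stein equation

### 2.1. Preliminary results

For $A\subseteq[N]$, let $g_A$ be the symmetric matrix $(g_{ij})_{i,j\in A}$ with zero diagonal, and let $\|g_A\|$ be its operator norm.

**Lemma 2.1.** *For each $p>0$ there is $C_p$ such that, with probability at least $1-C_pN^{-p}$, we have $\|g_A\|^2\le C_p|A|\log N$ for all $A\subseteq[N]$.*

*Proof.* If $|A|=s$, then $\mathbb E\|g_A\|\le C\sqrt s$, and $\|g_A\|$ is a $\sqrt2$-Lipschitz function of $g$. Hence $\mathbb P(\|g_A\|>C\sqrt s+y)\le \mathrm e^{-y^2/4}$. Take $y^2=4(p+2)s\log N$ and sum over the at most $N^s$ sets of each size $s$. ∎

The next lemma shows that near-optimal configurations have small local fields, whatever the potential. Put
$$
G(\sigma)=N^{-1/2}\sum_eg_e\sigma_e,\qquad \ell_i(\sigma)=N^{-1/2}\sum_{k\ne i}g_{ik}\sigma_k .
$$
We use Talagrand's comparison theorem [20, Section 2.4]. Let $(\Gamma_a)$ be a finite centred Gaussian family, and suppose that a process $(\zeta_a)$ satisfies
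$$
\mathbb P(|\zeta_a-\zeta_b|\ge y)\le2\exp\big(-y^2/(2\mathbb E(\Gamma_a-\Gamma_b)^2)\big)\qquad\text{for all }a,b\text{ and }y>0.
$$
Then $\mathbb E\max_{a,b}|\zeta_a-\zeta_b|\le L\,\mathbb E\max_a\Gamma_a$, where $L\ge1$ is an absolute constant.

**Lemma 2.2.** *For each $p>0$ there is $C_p$ such that, for every $w$, with probability at least $1-C_pN^{-p}$,*
$$
|\ell_i(\sigma)|\le \max(w+G)-(w+G)(\sigma)+C_p\sqrt{\log N}\qquad\text{for all }i\text{ and }\sigma .
$$

*Proof.* Let $c=16L$ and $\varepsilon=c/\sqrt N$. We may assume that $\varepsilon<1$. Fix $i$ and $y\ge1$, and write $G=G_0+\sigma_i\ell_i$, so that $G_0$ is independent of $\ell_i$. Let $m(\cdot)=\max(w+\cdot)$, and let $\sigma^0$ maximise $w+G_0$. Take an independent copy $G_0'$ of $G_0$, and put $G_\varepsilon=\sqrt{1-\varepsilon^2}\,G_0+\varepsilon G_0'$. Then
$$
m(G_\varepsilon)-m(G_0)\ge\varepsilon G_0'(\sigma^0)-\varepsilon^2\|G_0\|_\infty .
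$$
The first term on the right is centred normal with variance at most $c^2/2$. A union bound gives $\mathbb P(\|G_0\|_\infty>2N)\le \mathrm e^{-N}$. Thus the left-hand side is below $-2c^2-cy$ with probability at most $\mathrm e^{-y^2}+\mathrm e^{-N}$.

The pair $(G_0,G_\varepsilon)$ is exchangeable, so the same bound holds for the upper tail. Consequently
$$
\mathbb P\big(m(G_0+\varepsilon G_0')-m(G_0)>4c^2+cy\big)\le \mathrm e^{-y^2}+2\mathrm e^{-N}.
$$
By Markov's inequality, outside a $G_0$-event of probability $C(\mathrm e^{-y^2}+\mathrm e^{-N})$, the conditional median of this difference is at most $4c^2+cy$. The difference is a $c$-Lipschitz function of the Gaussian variables defining $G_0'$, so its conditional mean is then at most $5c^2+cy$. Fix such a $G_0$.

Let $\Delta_0=m(G_0)-(w+G_0)$, and let $\Lambda_k=\{\sigma:\Delta_0(\sigma)\le k\}$ for integers $k\ge1$. We have shown that
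$$
\mathbb E\max_{\Lambda_k}G_0'/\sqrt N\le k/c+5c+y .
$$
Suppose that $\sigma$ and $\tau$ differ in $s$ coordinates other than $i$. Then $\big||\ell_i(\sigma)|-|\ell_i(\tau)|\big|$ is bounded by the modulus of a centred normal variable of variance $4\min(s,N-1-s)/N$. This variance is at most $16s(N-1-s)/N^2$, which is the variance of the corresponding increment of $2G_0'/\sqrt N$. The comparison theorem therefore gives
$$
\mathbb E\max_{\Lambda_k}|\ell_i|\le1+2L(k/c+5c+y)\le k/8+Cy .
$$
By Gaussian concentration, this maximum exceeds its mean by $k/8+y$ with probability at most $\mathrm e^{-(k/8+y)^2/2}$. Summing over $k$, we find that with probability at least $1-C\mathrm e^{-y^2/2}$ we have $|\ell_i|\le\Delta_0/4+Cy$ everywhere. On this event, whenever $w(\sigma)$ is finite,
$$
m(G)-(w+G)(\sigma)\ge\Delta_0(\sigma)-|\ell_i(\sigma^0)|-|\ell_i(\sigma)|\ge\tfrac34\Delta_0(\sigma)-Cy\ge|\ell_i(\sigma)|-Cy .
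$$
Take $y$ to be a large multiple of $\sqrt{\log N}$, and use a union bound over $i$. ∎

For the rest of this section, $w$ is real-valued, $N\ge4$, and
$$
\beta=N^2,\qquad F=F_\beta,\qquad t\in[1/N,1],\qquad \delta=\sqrt{t/N}.
$$
Given $z\in\mathbb R^{\mathcal E}$, let $\mu$ be the Gibbs measure proportional to $\exp(\beta H_{z+\sqrt tg})$. The bracket $\langle\cdot\rangle$ denotes the average over independent samples from $\mu$. Note that the derivative of $H_{z+\sqrt tg}(\sigma)$ in $g_e$ is $\delta\sigma_e$.

**Lemma 2.3.** *Let $v\in\mathbb R^{\mathcal E}$ and $Y=v\cdot g$. Suppose that $r(\upsilon)=\delta\sum_ev_e\upsilon_e+\mathrm{const}$ equals $1$ at the configurations $\sigma^1,\dots,\sigma^k$, and let $\pi=\mu(\sigma^1)\cdots\mu(\sigma^k)$. Then, for every non-decreasing Lipschitz function $\psi$,*
$$
k\beta\,\mathbb E\big[\psi(Y)\,\pi\,\langle1-r\rangle\big]\le\mathbb E\big[Y\psi(Y)\,\pi\big].
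$$

*Proof.* The derivative of $\pi$, as a function of $g$, in the direction $v$ is $k\beta\pi\langle1-r\rangle$. By Gaussian integration by parts, the right-hand side minus the left-hand side is $|v|^2\,\mathbb E[\psi'(Y)\pi]\ge0$. ∎

### 2.2. A bound for the fourth derivatives

Define
$$
\rho_e(z)=\beta\,\mathbb E\big[\mu(\sigma_e=1)\,\mu(\sigma_e=-1)\big]=\frac N4\,\mathbb E\,\partial_e^2F(z+\sqrt t\,g).\tag{2.1}
$$
The following proposition bounds fourth derivatives in terms of these second derivatives.

**Proposition 2.4.** *There are non-negative functions $T_e^+$ and $T_e^-$ on $\mathbb R^{\mathcal E}$, depending on $t$ and $w$, with the following properties.*

*(i) If $h\in\mathcal H_4$ and $f=h\circ F$, then*
$$
N^2|\partial_e^4f_t(z)|\le C\Big(1+\frac{\log N}t\rho_e(z)+T_e^+(z)+T_e^-(z)\Big).
$$

*(ii) $T_e^+$ is non-decreasing in $z_e$, and $T_e^-$ is non-increasing in $z_e$.*

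*(iii) For every $z$,*
$$
\sum_e\big(T_e^+(z)+T_e^-(z)\big)\le C+\frac{C\log N}t\sum_e\rho_e(z).
$$

*Proof.* **Step 1: definitions.** To simplify notation, take $e=\{1,2\}$. Let $\Sigma_\pm=\{\sigma:\sigma_e=\pm1\}$ and $P_\pm=\mu(\Sigma_\pm)$. Let $\langle\cdot\rangle_\pm$ refer to $\mu$ conditioned on $\Sigma_\pm$. These conditional measures depend neither on $z_e$ nor on $g_e$.

For a configuration $\sigma$ and a set $A\supseteq e$, put
$$
Y_{\sigma,A}=\frac1{2\delta|A|}\sum_{l\in e}\ \sum_{k\in A\setminus\{l\}}\sigma_l\sigma_kg_{lk},\qquad 
r_{\sigma,A}(\upsilon)=\frac{\sigma_1\upsilon_1+\sigma_2\upsilon_2}{2}\cdot\frac1{|A|}\sum_{k\in A}\sigma_k\upsilon_k .
$$
If we write $Y_{\sigma,A}=v\cdot g$, then $r_{\sigma,A}(\upsilon)=\delta\sum_{e'}v_{e'}\upsilon_{e'}+1/|A|$, as Lemma 2.3 requires. The function $r_{\sigma,A}$ has three properties that we shall use:

- it is at most $1$ everywhere;
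- it equals $1$ if $\sigma_k\upsilon_k$ is constant on $A$;
- it vanishes if $\upsilon_e\ne\sigma_e$.

Apply Lemma 2.2 to the potential that equals $H_z/\sqrt t$ on $\Sigma_\pm$ and $-\infty$ elsewhere. The Gibbs average of an energy lies within $N\log2/\beta$ of its maximum, and $\beta\sqrt t\ge N$. So there is an event $\mathcal G$, of probability at least $1-CN^{-100}$, on which $\langle|\ell_1|+|\ell_2|\rangle_\pm\le C\sqrt{\log N}$ and the conclusion of Lemma 2.1 holds. Since $Y_{\sigma,[N]}=(\sigma_1\ell_1+\sigma_2\ell_2)/(2\sqrt t)$, we can fix
$$
K=C_1\sqrt{(\log N)/t},
$$
with $C_1$ absolute, so that
$$
2\big\langle|Y_{\sigma,[N]}|\big\rangle_\pm+\frac{|g_e|}{\delta(N-2)}\le K\qquad\text{on }\mathcal G.\tag{2.2}
$$
All the integrands below, including their powers of $\beta$, are bounded by $CN^{10}(1+|g|^2)$. By the Cauchy–Schwarz inequality, an event of probability $CN^{-100}$ therefore contributes at most $C$ to their expectations.

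For $\sigma,\tau$ with $\sigma_e=\tau_e$, let
$$
A=A(\sigma,\tau)=\{k:\sigma_k\tau_k=\sigma_1\tau_1\}\supseteq e,\qquad d=d(\sigma,\tau)=1-|A|/N .
$$
We define
$$
T_e^\pm(z)=\beta\,\mathbb E\Big[P_\pm^2\,\big\langle d\,(K+|Y_{\sigma,A}|)^2\big\rangle_\pm\Big].
$$
Only the factor $P_\pm^2$ depends on $z_e$, and this proves (ii).

**Step 2: proof of (iii).** Fix $\sigma$ and $\tau$. The edges with $\sigma_e=\tau_e$ are those contained in one of the two level sets of $k\mapsto\sigma_k\tau_k$. Let $A$ be one of these sets, and put $y_i=\sigma_i\sum_{k\in A\setminus\{i\}}g_{ik}\sigma_k$ for $i\in A$. Then $\sum_iy_i^2\le|A|\,\|g_A\|^2$. For the edge $\{i,j\}\subseteq A$, the variable $Y_{\sigma,A}$ equals $(y_i+y_j)/(2\delta|A|)$. Hence, on the event of Lemma 2.1,
$$
\sum_{e\subseteq A}d\,(K+|Y_{\sigma,A}|)^2\le\frac{|A^c|}N\Big(K^2|A|^2+\frac{\|g_A\|^2}{\delta^2}\Big)\le CK^2|A||A^c| .
$$
Now $|A||A^c|$ is the number of edges with $\sigma_e\ne\tau_e$, so $\beta\,\mathbb E\langle|A||A^c|\rangle=2\sum_e\rho_e$. Averaging over $\sigma$, $\tau$ and $g$ proves (iii).

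**Step 3: moving two derivatives onto the adjacent couplings.** Return to $e=\{1,2\}$. Let $X_\pm=\beta^{-1}\log\sum_{\sigma\in\Sigma_\pm}\exp(\beta H_{z+\sqrt tg}(\sigma))$, so that $F=\beta^{-1}\log(\mathrm e^{\beta X_+}+\mathrm e^{\beta X_-})$. Write $D_\pm=\partial/\partial X_\pm$ and $S=D_++D_-$. On functions of $(X_+,X_-)$,
$$
N^2\partial_e^4=(D_+-D_-)^4=S^4-8S^2D_+D_-+16D_+^2D_-^2 .
$$
We have $S^jh(F)=h^{(j)}(F)$ and
$$
\Theta:=D_+D_-h(F)=\big(h''(F)-\beta h'(F)\big)P_+P_- .
$$
It follows that
$$
N^2|\partial_e^4f_t(z)|\le1+16\rho_e+16\,|\mathbb ED_+D_-\Theta| .\tag{2.3}
$$
Since $|D_\pm P_+|=|D_\pm P_-|=\beta P_+P_-$, we also have
$$
|D_+^aD_-^b\Theta|\le C\beta^{1+a+b}P_+P_-,\qquad a,b\in\{0,1\}.\tag{2.4}
$$

For $k\ge3$, let $\gamma_k^\pm=(g_{1k}\pm g_{2k})/\sqrt2$. These are independent standard normal variables. On $\Sigma_\pm$, the Hamiltonian depends on them only through $\sqrt2\,\delta\sum_k\gamma_k^\pm\sigma_1\sigma_k$. Put $n=N-2$ and $m_k^\pm=\langle\sigma_1\sigma_k\rangle_\pm$, and define
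$$
a_\pm=\frac1{\sqrt2\,\delta n}\sum_{k\ge3}\gamma_k^\pm m_k^\pm,\qquad b_\pm=\frac1n\sum_{k\ge3}\big(1-(m_k^\pm)^2\big).
$$
The derivatives of $X_+$ and $m_k^+$ in $\gamma_k^+$ are $\sqrt2\,\delta m_k^+$ and $\sqrt2\,\beta\delta(1-(m_k^+)^2)$. For a smooth function $\Xi$ of $X_+$, bounded together with its derivative, integration by parts in $\gamma^+$ gives
$$
\mathbb E[a_+\Xi]=\mathbb E[(1-b_+)D_+\Xi]+\beta\,\mathbb E[b_+\Xi].
$$
Equivalently, $\mathbb ED_+\Xi=\mathbb E[(a_++b_+(D_+-\beta))\Xi]$. The same identity holds for the minus sign.

The variables $X_+,a_+,b_+$ do not depend on $\gamma^-$, and $X_-,a_-,b_-$ do not depend on $\gamma^+$. We may therefore apply the two identities in succession. With (2.4), this gives
$$
|\mathbb ED_+D_-\Theta|\le C\,\mathbb E\big[\beta P_+P_-(|a_+|+\beta b_+)(|a_-|+\beta b_-)\big].
$$
Now $a_\pm=(N/n)\langle Y_{\sigma,[N]}\rangle_\pm\mp g_e/(\delta n)$. By (2.2), we can replace $|a_\pm|$ by $K$ at an additive cost $C$.

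Next we replace $q=P_+P_-$ by its square. As a function of $g_e$, we have $q=\frac14\operatorname{sech}^2(\beta\delta g_e+\mathrm{const})$, so that $q''=(\beta\delta)^2(4q-24q^2)$. Integrating over $g_e$ alone, and using $\beta\delta\ge N$,
$$
4\,\mathbb Eq-24\,\mathbb Eq^2=(\beta\delta)^{-2}\,\mathbb E[(g_e^2-1)q]\le\mathbb Eq+\mathbb E\big[g_e^2\,\mathbf 1(|g_e|>N)\big].
$$
Thus $\mathbb Eq\le8\,\mathbb Eq^2+C\mathrm e^{-N}$, and $b_\pm$ do not depend on $g_e$.

Finally, $b_\pm=(2N/n)\langle d\rangle_\pm\le4\langle d\rangle_\pm$. Writing $V_\pm=P_\pm^2\langle d\rangle_\pm$, we conclude that
$$
|\mathbb ED_+D_-\Theta|\le C\Big(1+K^2\rho_e+K\beta^2\,\mathbb E[V_+P_-+V_-P_+]+\beta^3\,\mathbb E[V_+V_-]\Big).\tag{2.5}
$$

**Step 4: removing the third and fourth configurations.** Let $\psi(y)=K+\max(y,0)$, and put
$$
I=\beta^2\,\mathbb E\big[P_+^2P_-\langle d\,\psi(Y_{\sigma,A})\rangle_+\big].
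$$
Fix $\sigma,\tau\in\Sigma_+$, and apply Lemma 2.3 with $k=2$ and $r=r_{\sigma,A}$. This function equals $1$ at $\sigma$ and $\tau$, is at most $1$, and vanishes on $\Sigma_-$. Hence $\langle1-r\rangle\ge P_-$, and
$$
2\beta\,\mathbb E\big[\psi(Y_{\sigma,A})\mu(\sigma)\mu(\tau)P_-\big]\le\mathbb E\big[(K+|Y_{\sigma,A}|)^2\mu(\sigma)\mu(\tau)\big].
$$
Multiplying by $\beta d(\sigma,\tau)$ and summing over $\sigma,\tau$ gives $2I\le T_e^+$. Since $\psi\ge K$, we obtain $K\beta^2\,\mathbb E[V_+P_-]\le T_e^+$. In the same way, $K\beta^2\,\mathbb E[V_-P_+]\le T_e^-$.

Now fix $\sigma,\tau\in\Sigma_+$ and $\sigma'\in\Sigma_-$. Apply Lemma 2.3 with $k=3$, with the constant function $1$ in place of $\psi$, and with $r=r_{\sigma,A}+r_{\sigma',[N]}$. The first summand vanishes on $\Sigma_-$, and the second vanishes on $\Sigma_+$. So $r\le1$, with equality at $\sigma$, $\tau$ and $\sigma'$. For $\tau'\in\Sigma_-$ we have $1-r(\tau')=2d(\sigma',\tau')$. Therefore, with $\pi=\mu(\sigma)\mu(\tau)\mu(\sigma')$,
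$$
6\beta\,\mathbb E\Big[\pi\sum_{\tau'\in\Sigma_-}\mu(\tau')d(\sigma',\tau')\Big]\le\mathbb E\big[\pi\,(Y_{\sigma,A}+Y_{\sigma',[N]})\big].
$$
Multiply by $\beta^2d(\sigma,\tau)$ and sum over $\sigma,\tau,\sigma'$. By (2.2), the average of $Y_{\sigma',[N]}$ over $\Sigma_-$ is at most $K$ on $\mathcal G$. We obtain
$$
6\beta^3\,\mathbb E[V_+V_-]\le I+C\le T_e^++C .
$$
Substituting these bounds into (2.5) and (2.3) proves (i). ∎

## 3. Bounds for the distributional distance between $M(\xi)$ and $M(g)$

### 3.1. Preliminary lemmas

Let $X$ have mean zero and variance one. Its zero bias transform $X^*$, introduced in [11], is defined by
$$
\mathbb Ek(X^*)=\mathbb E\Big[X\int_0^Xk(y)\,\mathrm dy\Big].
$$
For $u$ with three bounded continuous derivatives, put
$$
R(u)=\mathbb E[u'(X)-Xu(X)]=\mathbb Eu'(X)-\mathbb Eu'(X^*).
$$

**Lemma 3.1.** *(i) If $|X|\le B$ and $\mathbb EX^3=0$, then $|R(u)|\le2B^2\,\mathbb E|u'''(X^*)|$.*

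*(ii) If $|X|\le B$ and $k$ is non-negative and monotone, then $\mathbb Ek(X^*)\le2B^2\,\mathbb Ek(X)$.*

*(iii) If $\mathbb EX^4\le m$, then $|R(u)|\le Cm^{3/4}\|u''\|_\infty$ and*
$$
\big|R(u)+\tfrac12\,\mathbb EX^3\,\mathbb Eu''(X)\big|\le Cm\|u'''\|_\infty .
$$

*Proof.* Taylor's formula at the origin gives
$$
R(u)=-\tfrac12\,\mathbb EX^3\,u''(0)+\mathbb E\int_0^X\Big((X-y)-\tfrac12X(X-y)^2\Big)u'''(y)\,\mathrm dy .
$$
When $|X|\le B$, the bracket is at most $2B^2|X|$ in modulus, because $B\ge1$. This proves (i). The second bound in (iii) follows from the same formula and $|u''(0)-\mathbb Eu''(X)|\le\|u'''\|_\infty$. The first follows by expanding to one order less.

For (ii), we may suppose by reflection that $k$ is non-decreasing. Then
$$
\mathbb Ek(X^*)\le B^2\,\mathbb Ek(X)+Bk(0)\,\mathbb E\max(-X,0).
$$
Since $X$ is centred, $k(0)\,\mathbb E\max(-X,0)=k(0)\,\mathbb E\max(X,0)\le B\,\mathbb Ek(X)$. ∎

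We use the Stein equation one value of $t$ at a time. Let $f$ be smooth with bounded derivatives, and put
$$
\lambda=\sqrt{1-t},\qquad x(t)=\lambda\xi+\sqrt t\,g,\qquad \Psi(t)=\mathbb Ef(x(t))=\mathbb Ef_t(\lambda\xi).
$$
Write $\xi^{e,y}$ for $\xi$ with its $e$-th coordinate replaced by $y$. By the heat equation, for $0<t<1$,
$$
\Psi'(t)=\frac12\sum_e\mathbb E\big[u_e'(\xi_e)-\xi_eu_e(\xi_e)\big],\qquad u_e(y)=\lambda^{-1}\partial_ef_t(\lambda\xi^{e,y}).\tag{3.1}
$$
Here $u_e$ is independent of $\xi_e$, and $u_e^{(k)}(y)=\lambda^{k-1}\partial_e^{k+1}f_t(\lambda\xi^{e,y})$.

Convolution with the standard normal density changes a $1$-Lipschitz function by at most $1$, and produces a bounded multiple of a function in $\mathcal H_6$. Hence, for integrable random variables $U$ and $V$,
$$
d_{\mathrm W}(U,V)\le2+C\sup_{h\in\mathcal H_6}|\mathbb Eh(U)-\mathbb Eh(V)| .\tag{3.2}
$$
Finally, if $|\xi_e|\le B$ for all $e$, then Bernstein's inequality and a union bound give
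$$
\mathbb E\max_\sigma\Big|N^{-1/2}\sum_e\xi_e\sigma_e\Big|\le C(N+B\sqrt N).\tag{3.3}
$$

### 3.2. Approximation theorems

**Theorem 3.2.** *Suppose that the $\xi_e$ are independent, with $\mathbb E\xi_e=0$, $\mathbb E\xi_e^2=1$, $\mathbb E\xi_e^3=0$ and $|\xi_e|\le B$. Then, for every $N\ge2$ and every potential $w$,*
$$
d_{\mathrm W}\big(M(\xi),M(g)\big)\le CB^4\log^2N .
$$

*Proof.* By replacing the value $-\infty$ with $-a$ and letting $a\to\infty$, we may assume that $w$ is real-valued. Let
$$
t_0=C_2B^4(\log N)/N,
$$
where $C_2$ is a large absolute constant. If $t_0>1/2$, the result follows from (3.3) and its Gaussian analogue. So assume that $t_0\le1/2$. In particular, $N$ is large, $B^4\le N$, and the right-hand side of (3.3) is at most $CN$. With $\beta=N^2$ we have $|F-M|\le1$, so it suffices to compare $F(\xi)$ and $F(g)$.

Let $t\in[t_0,1)$. Write $\xi^{(e)}$ for $\xi$ with its $e$-th coordinate replaced by an independent copy of $\xi_e^*$, and put
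$$
Q(t)=\sum_e\mathbb E\rho_e(\lambda\xi),\qquad Q^*(t)=\sum_e\mathbb E\rho_e(\lambda\xi^{(e)}).
$$
Let $f=h\circ F$ with $h\in\mathcal H_4$. By (3.1) and Lemma 3.1(i),
$$
|\Psi'(t)|\le B^2\sum_e\mathbb E\big|\partial_e^4f_t(\lambda\xi^{(e)})\big| .
$$
We bound each summand by Proposition 2.4(i). By Proposition 2.4(ii) and Lemma 3.1(ii),
$$
\mathbb ET_e^\pm(\lambda\xi^{(e)})\le2B^2\,\mathbb ET_e^\pm(\lambda\xi).
$$
On the right, the argument $\lambda\xi$ is the same for every $e$, so we can sum using Proposition 2.4(iii). The result is
$$
|\Psi'(t)|\le CB^4\Big(1+\frac{\log N}{tN^2}\big(Q(t)+Q^*(t)\big)\Big).\tag{3.4}
$$

We now bound $Q$ and $Q^*$. By (2.1), the definition of the zero bias transform, and (3.3),
$$
\frac4NQ^*(t)=\frac1\lambda\,\mathbb E\Big\langle N^{-1/2}\sum_e\xi_e\sigma_e\Big\rangle\le\frac{CN}\lambda .
$$
For the choice $h(y)=y$, formula (3.1) reads $\Psi'=2(Q-Q^*)/N$. Applying (3.4) to this choice gives
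$$
Q-Q^*\le CB^4N+\frac{CB^4\log N}{tN}(Q+Q^*).
$$
If $C_2$ is large enough, the coefficient of $Q+Q^*$ is at most $1/2$ for $t\ge t_0$. Hence
$$
Q(t)+Q^*(t)\le CN^2/\lambda,\qquad t_0\le t<1.\tag{3.5}
$$
Inserting (3.5) into (3.4), we obtain, for every $h\in\mathcal H_4$,
$$
\big|\mathbb Eh(F(x(t_0)))-\mathbb Eh(F(g))\big|\le CB^4\log N\int_{t_0}^1\frac{\mathrm dt}{t\sqrt{1-t}}\le CB^4\log^2N .
$$
By (3.2), the same bound holds for $d_{\mathrm W}(F(x(t_0)),F(g))$.

It remains to compare $F(x(t_0))$ with $F(\xi)$. Let $\lambda=\sqrt{1-t_0}$. By (3.3), $\mathbb E|F(\xi)-F(\lambda\xi)|\le Ct_0N$. Since $F$ is convex, the difference $J=F(x(t_0))-F(\lambda\xi)$ satisfies
$$
\sqrt{t_0}\;g\cdot\nabla F(\lambda\xi)\le J\le\sqrt{t_0}\;g\cdot\nabla F(x(t_0)).
$$
By Gaussian integration by parts and (3.5), the upper bound has expectation $4t_0Q(t_0)/N\le Ct_0N$. Given $\xi$, the lower bound is centred normal with variance at most $t_0N/2$. Therefore
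$$
\mathbb E|J|=\mathbb EJ+2\,\mathbb E\max(-J,0)\le C\big(t_0N+\sqrt{t_0N}\big)\le CB^4\log N .
$$
The triangle inequality completes the proof. ∎

**Corollary 3.3.** *(i) Under the hypotheses of Theorem 3.2, for every $\beta\ge1$,*
$$
d_{\mathrm W}(F_\beta(\xi),F_\beta(g))\le CB^4\log^2N .
$$

*(ii) Let the $\xi_e$ be independent copies of a fixed variable $X$ whose first three moments are $0$, $1$ and $0$. Uniformly in $w$, the distance $d_{\mathrm W}(M(\xi),M(g))$ is $O(\log^4N)$ if $X$ is subgaussian. It is $O(N^\varepsilon)$ for every $\varepsilon>0$ if $X$ has finite moments of all orders.*

*Proof.* (i) Let $\Gamma$ and $(\Gamma_\sigma)$ be independent standard Gumbel variables. For each $x$,
$$
\max_\sigma\big(H_x(\sigma)+\Gamma_\sigma/\beta\big)\ \text{ has the law of }\ F_\beta(x)+\Gamma/\beta .\tag{3.6}
$$
Apply Theorem 3.2 conditionally on $(\Gamma_\sigma)$, and use $\mathbb E|\Gamma|/\beta\le C$.

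(ii) Choose $B\ge2$ such that $\mathbb E[|X|^3\mathbf 1(|X|>B)]\le N^{-4}$. In the two cases we can take $B=O(\sqrt{\log N})$ and $B=O(N^{\varepsilon/5})$, respectively. Let $\Omega$ be the union of $\{|X|>B\}$ and an independent event of probability $N^{-2}$.

The first three moments of $X$ given $\Omega$ tend to $0$, $1$ and $0$. For large $N$ they are therefore the moments of a two-point law whose atoms are close to $\pm1$. On $\Omega$, replace $X$ by a sample from this law. The new variable $X'$ satisfies the hypotheses of Theorem 3.2, and $\mathbb E|X-X'|=O(N^{-2})$. The conclusion follows because $|M(x)-M(x')|\le N^{-1/2}\sum_e|x_e-x_e'|$. ∎

When $w=0$, the free energy is an even function of the couplings at each site. This allows us to remove the third moment condition at positive temperature. The proof adapts the two-step argument of [10, Section 3.1]: the third-order term is an odd function, and it is estimated by a second Gaussian comparison.

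**Theorem 3.4.** *Let $w=0$ and $0<\beta<\infty$. Suppose that the $\xi_e$ are independent, with $\mathbb E\xi_e=0$, $\mathbb E\xi_e^2=1$ and $\mathbb E\xi_e^4\le m$. Then*
$$
d_{\mathrm W}\big(\beta F_\beta(\xi),\beta F_\beta(g)\big)\le C\big(1+m^{3/2}\beta^6\big).
$$

*Proof.* Let $h\in\mathcal H_6$ and $f=h(\beta F_\beta)$. A partial derivative of $\beta F_\beta$ of order $k$ is $(\beta/\sqrt N)^k$ times a joint cumulant of variables with values $\pm1$. Hence every partial derivative of $f$ of order $k\in\{1,\dots,6\}$ is bounded by $C(\beta/\sqrt N)^k$. By (3.1) and Lemma 3.1(iii),
$$
|\Psi'(t)|\le Cm\beta^4+Cm^{3/4}\sum_e\big|\mathbb E\,\partial_e^3f(x(t))\big| .\tag{3.7}
$$

Fix $e$ and $i\in e$, and condition on the coordinates of $x(t)$ that do not involve $i$. Changing the signs of the other $N-1$ coordinates has the same effect as flipping $\sigma_i$. So $f$ is an even function of these coordinates, and $\partial_e^3f$ is an odd function of them. The expectation of $\partial_e^3f$ would therefore vanish if they were standard normal.

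These coordinates are independent, with mean zero, variance one and fourth moment at most $Cm$. Apply (3.1) to the function $\partial_e^3f$ of these $N-1$ variables, and use the first bound in Lemma 3.1(iii). This gives
$$
\big|\mathbb E\,\partial_e^3f(x(t))\big|\le CNm^{3/4}(\beta/\sqrt N)^6=Cm^{3/4}\beta^6N^{-2}.
$$
Substitute this into (3.7), integrate over $t$, and use (3.2) together with $m\beta^4\le1+m^{3/2}\beta^6$. ∎

**Proposition 3.5.** *Let the $\xi_e$ be independent uniform signs. The distance in Theorem 3.4 does not tend to zero for any fixed $\beta<1$. The supremum over $w$ of the distance in Theorem 3.2 does not tend to zero either.*

*Proof.* Let $w=0$ and $\beta<1$. Aizenman, Lebowitz and Ruelle [1] showed that, for both Gaussian and $\pm1$ couplings, $\beta F_\beta-N(\log2+\beta^2/4)$ converges to a normal law with variance
$$
-\tfrac12\log(1-\beta^2)-\tfrac12\beta^2+\tfrac18\beta^4(\mathbb E\xi_e^4-3).
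$$
The two limits are different, and they remain different after adding an independent Gumbel variable. The first claim follows from the lower semicontinuity of $d_{\mathrm W}$. The second follows in the same way from (3.6), because the distance between two mixtures is at most the average of the distances. ∎

### 3.3. Examples

In these examples, the $\xi_e$ are independent uniform signs.

#### 3.3.1. Finite-size corrections and limit laws

Theorem 3.2 gives
$$
|\mathbb EM(\xi)-\mathbb EM(g)|\le C\log^2N
$$
and
$$
\Big|\,\mathbb E|M(\xi)-\mathbb EM(\xi)|-\mathbb E|M(g)-\mathbb EM(g)|\,\Big|\le C\log^2N .
$$
Let $w=0$ and $a>0$. If $N\mathsf P_*-\mathbb EM$ is asymptotic to $cN^a$ for one of the two models, then it is so for the other, with the same constant $c$. The same is true of the mean absolute deviation.

Moreover, let $b_N/\log^2N\to\infty$, and let $a_N$ be arbitrary. Then $(M(\xi)-a_N)/b_N$ converges in law if and only if $(M(g)-a_N)/b_N$ does, and the limits coincide. This covers the scales $N^{1/6}$ and $N^{1/4}$ mentioned in Section 1.1.

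#### 3.3.2. Superconcentration and the central limit theorem

Let $w(\sigma)=b\sum_i\sigma_i$. Chen, Handschy and Lerman [7] proved that $\operatorname{Var}M(g)=o(N)$ if $b=0$. They also proved that $(M(g)-\mathbb EM(g))/\sqrt N$ has a non-degenerate normal limit if $b\ne0$.

By Theorem 3.2, the central limit theorem holds for $\pm1$ couplings with the same limit. If $b=0$, then $W=M(\xi)-\mathbb EM(\xi)$ satisfies $\mathbb E|W|=o(\sqrt N)$, while $\mathbb EW^4\le CN^2$ by the bounded differences inequality. Hölder's inequality gives
$$
\operatorname{Var}M(\xi)\le(\mathbb E|W|)^{2/3}(\mathbb EW^4)^{1/3}=o(N).
$$
Thus the ground state energy with $\pm1$ couplings is superconcentrated.

#### 3.3.3. Extremal cuts of dense random graphs

Let $\mathbb G=G(N,1/2)$, and let $e(\mathbb G)$ be its number of edges. Take $\xi_e=-1$ on the edges of $\mathbb G$ and $\xi_e=1$ elsewhere. Then
$$
\operatorname{MaxCut}(\mathbb G)-\frac{e(\mathbb G)}2=\frac{\sqrt N}4M(\xi),\qquad\text{with }\ w(\sigma)=-\frac1{\sqrt N}\sum_e\sigma_e .
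$$
For even $N$, reverse the sign of $\xi$, and let $w$ be $0$ on balanced configurations and $-\infty$ elsewhere. Then the minimum bisection satisfies
$$
\operatorname{MinBis}(\mathbb G)-\frac{e(\mathbb G)}2=\frac N8-\frac{\sqrt N}4M(\xi).
$$
In both cases the left-hand side is of order $N^{3/2}$. By Theorem 3.2, its law is within Wasserstein distance $C\sqrt N\log^2N$ of the law of the right-hand side with $g$ in place of $\xi$.

## References

1. M. Aizenman, J. L. Lebowitz and D. Ruelle. Some rigorous results on the Sherrington–Kirkpatrick spin glass model. *Comm. Math. Phys.* **112** (1987) 3–20.
2. T. Aspelmeier, A. Billoire, E. Marinari and M. A. Moore. Finite-size corrections in the Sherrington–Kirkpatrick model. *J. Phys. A* **41** (2008) 324008.
3. A. D. Barbour. Stein's method for diffusion approximations. *Probab. Theory Related Fields* **84** (1990) 297–322.
4. S. Boettcher. Extremal optimization for Sherrington–Kirkpatrick spin glasses. *Eur. Phys. J. B* **46** (2005) 501–505.
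5. P. Carmona and Y. Hu. Universality in Sherrington–Kirkpatrick's spin glass model. *Ann. Inst. H. Poincaré Probab. Statist.* **42** (2006) 215–222.
6. S. Chatterjee. A simple invariance theorem. arXiv:math/0508213, 2005.
7. W.-K. Chen, M. Handschy and G. Lerman. On the energy landscape of the mixed even $p$-spin model. *Probab. Theory Related Fields* **171** (2018) 53–95.
8. W.-K. Chen and W.-K. Lam. Universality of superconcentration in the Sherrington–Kirkpatrick model. *Random Structures Algorithms* **64** (2024).
9. V. Chernozhukov, D. Chetverikov and K. Kato. Comparison and anti-concentration bounds for maxima of Gaussian random vectors. *Probab. Theory Related Fields* **162** (2015) 47–70.
10. R. E. Gaunt. Stein's method for functions of multivariate normal random variables. *Ann. Inst. H. Poincaré Probab. Statist.* **56** (2020) 1484–1513.
11. L. Goldstein and G. Reinert. Stein's method and the zero bias transformation with application to simple random sampling. *Ann. Appl. Probab.* **7** (1997) 935–952.
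12. F. Götze. On the rate of convergence in the multivariate CLT. *Ann. Probab.* **19** (1991) 724–739.
13. F. Guerra and F. L. Toninelli. The thermodynamic limit in mean field spin glass models. *Comm. Math. Phys.* **230** (2002) 71–79.
14. M. Palassini. Ground-state energy fluctuations in the Sherrington–Kirkpatrick model. *J. Stat. Mech.* (2008) P10005.
15. R. G. Palmer and C. M. Pond. Internal field distributions in model spin glasses. *J. Phys. F* **9** (1979) 1451–1459.
16. G. Parisi and T. Rizzo. Large deviations in the free energy of mean-field spin glasses. *Phys. Rev. Lett.* **101** (2008) 117205.
17. D. Sherrington and S. Kirkpatrick. Solvable model of a spin-glass. *Phys. Rev. Lett.* **35** (1975) 1792–1796.
18. M. Talagrand. Gaussian averages, Bernoulli averages, and Gibbs' measures. *Random Structures Algorithms* **21** (2002) 197–204.
19. M. Talagrand. The Parisi formula. *Ann. of Math.* **163** (2006) 221–263.
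20. M. Talagrand. *Upper and Lower Bounds for Stochastic Processes.* Springer, 2014.
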